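\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\GL{\operatorname{GL}}
\def\PGL{\operatorname{PGL}}
\def\SL{\operatorname{SL}}
\def\Jac{\operatorname{Jac}}
\def\Nrd{\operatorname{Nrd}}
\def\Trd{\operatorname{Trd}}
\def\End{\operatorname{End}}
\def\Aut{\operatorname{Aut}}
\def\vol{\operatorname{vol}}
\def\tr{\operatorname{tr}}
\def\st{{\rm st}}
\def\un{{\rm un}}

\title{Jacobians and regulators of isospectral congruence manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

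\begin{abstract}
D. Prasad and C. S. Rajan conjectured that isospectral compact Riemann surfaces have isogenous Jacobians, up to conjugation by an automorphism of $\C$. We prove this, without conjugation, when one of the two surfaces is a congruence surface. We also show that the conjecture is false in general, by an example of genus $9$.
The positive result comes from a transplantation of cohomology by Hecke correspondences. For representation equivalent congruence quotients of $(\HH^2)^r\times(\HH^3)^s$, the same transplantation shows that the squared regulator quotients are rational in every degree if $r\geq1$, and away from dihedral classes if $r=0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact Riemann surface of genus at least $2$, equipped with its hyperbolic metric. Two such surfaces are isospectral if their Laplacians on functions have the same eigenvalues with the same multiplicities. For curves over a finite field, Tate's theorem says that the eigenvalues of Frobenius determine the Jacobian up to isogeny. In \cite{PR2003}, Prasad and Rajan put forward an archimedean analogue: if $X_1$ and $X_2$ are isospectral, then
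\begin{align}\label{E:PR}
\Jac(X_2)\mbox{ is isogenous to }{}^\sigma\!\Jac(X_1)\mbox{ for some }\sigma\in\Aut(\C).
\end{align}
They verified this for the examples of Vign\'eras \cite{Vigneras1980}, and for those which the method of Sunada \cite{Sunada1985} produces from groups of holomorphic automorphisms.

This paper studies (\ref{E:PR}) with no assumption on how the isospectral pair was obtained. We call $X$ a congruence surface if it is uniformized by a congruence lattice attached to a quaternion algebra (see \S\,\ref{SS:lattices}).

\begin{thm}[Theorem \ref{T:Jacobian}]\label{T:main 1}
Let $X_1$ be a compact congruence surface and $X_2$ a compact hyperbolic surface isospectral to it. Then $X_2$ is a congruence surface, and $\Jac(X_1)$ and $\Jac(X_2)$ are isogenous.
\end{thm}

Some hypothesis on $X_1$ is necessary.

\begin{thm}[Theorem \ref{T:example}]\label{T:main 2}
There are isospectral Riemann surfaces $X_1$ and $X_2$ of genus $9$, both defined over $\Q(\sqrt{-1})$, for which (\ref{E:PR}) fails.
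\end{thm}

For a closed Riemannian manifold $X$ of any dimension, an invariant related to the Jacobian is the regulator $R_i(X)$. It is the covolume of the image of $H^i(X,\Z)$ in $H^i(X,\R)$ for the $L^2$-norm of harmonic forms. Put
\[
G_\infty=\PGL_2(\R)^r\times\PGL_2(\C)^s,\quad \HH=(\HH^2)^r\times(\HH^3)^s.
\]
Two quotients $\Gamma_1\backslash\HH$ and $\Gamma_2\backslash\HH$ are representation equivalent if $L^2(\Gamma_1\backslash G_\infty)\cong L^2(\Gamma_2\backslash G_\infty)$. When $r=0$ and $X$ is a congruence quotient, let $R_i^\st(X)$ be the regulator of the part of $H^i(X,\Z)$ orthogonal to the classes of dihedral automorphic representations.

\begin{thm}[Theorem \ref{T:regulator}]\label{T:main 3}
Let $X_1$ and $X_2$ be representation equivalent closed congruence quotients of $\HH$. For all $i$, we have
\[
\frac{R_i(X_1)^2}{R_i(X_2)^2}\in\Q^\times\quad\mbox{if $r\geq1$},\qquad
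\frac{R_i^\st(X_1)^2}{R_i^\st(X_2)^2}\in\Q^\times\quad\mbox{if $r=0$}.
\]
For hyperbolic $3$-manifolds whose invariant trace field is not stable under complex conjugation, it suffices that $X_1$ and $X_2$ be isospectral on functions.
\end{thm}

\begin{rmk}
For representation equivalent $3$-manifolds, the rationality of the full quotient follows from the Cheeger--M\"uller theorem. In higher dimension that theorem controls only an alternating product over all degrees. We do not treat the dihedral classes when $r=0$ and $s\geq2$. We also do not decide (\ref{E:PR}) for arithmetic surfaces which are not congruence.
\end{rmk}

We now describe the closest earlier results. Reid \cite{Reid1992} proved that isospectral arithmetic surfaces are commensurable, and Chinburg--Hamilton--Long--Reid \cite{CHLR2008} proved that the lengths of closed geodesics determine the commensurability class of an arithmetic hyperbolic $3$-manifold. Rajan \cite{Rajan2007} used the work of Labesse and Langlands \cite{LL1979} to show that certain adelically conjugate lattices are representation equivalent. Bartel and Page proved the rationality of squared regulator quotients for Sunada pairs in \cite{BP2016}, and gave sufficient conditions for it for Vign\'eras pairs in \cite{BP2024}. The passage from a Hecke isomorphism to the rationality of a regulator quotient in \S\,\ref{SS:regulator} is their argument.

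In \cite{PR2003}, \cite{Rajan2007}, \cite{BP2016}, and \cite{BP2024}, a group-theoretic relation between the two lattices is given at the outset. We recover such a relation from the spectrum. In Proposition \ref{P:measures} we show that the spectrum determines the distribution of the reduced traces of the lattice in the finite adeles. The tools are the Chebotarev theorem for closed geodesics and the count of conjugacy classes which underlies the stabilization in \cite{LL1979}. Characters of $\GL_2$ over a local field depend only on trace and determinant, so this distribution determines the dimensions of the spaces of invariants. This leads to the transplantation of Theorem \ref{T:transplantation}. The example in \S\,\ref{S:example} is independent of the rest. It is an instance of Sunada's method in which some of the isometries reverse the orientation.

\section{Transplantation of cohomology}

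\subsection{Lattices, trace measures}\label{SS:lattices}

Let $k$ be a number field with ring of adeles $\A$. Let $B$ be a quaternion division algebra over $k$ which is split at exactly $r$ real places, let $s$ be the number of complex places, and assume $r+s\geq1$. We write $B^1$ for the kernel of the reduced norm, $B_f=B\otimes_k\A_f$, and $G=B^\times/k^\times$. The image in $G$ of a subgroup $\Delta$ of $B^\times$ is denoted by $P\Delta$. The split archimedean places embed $G$ in $G_\infty$. By strong approximation, $B^1$ is dense in $B_f^1$.

A lattice in $G_\infty$ is arithmetic if, for some such $k$, $B$, and embedding, it is commensurable with $P\mathcal O^1$ for an order $\mathcal O$ of $B$. It is then contained in $G$ (cf.\,\cite{Borel1981}). It is a congruence lattice if it contains $P(B^1\cap\Lambda)$ for some open compact subgroup $\Lambda$ of $B_f^1$. A congruence quotient is a manifold $\Gamma\backslash\HH$, where $\Gamma$ is a torsion-free congruence lattice in the identity component $G_\infty^\circ$. All surfaces in this paper are oriented.

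Let $\Gamma\subset G$ be an arithmetic lattice, and $N_\Gamma$ its image under $\Nrd:G\to k^\times/k^{\times2}$. This is a finite group. For $a\in k^\times$, put
\[
\Gamma^a=\{\gamma\in B^\times\,\vert\,\Nrd(\gamma)=a,\ \gamma k^\times\in\Gamma\},
\]
and let $\Lambda_\Gamma^a$ be the closure of $\Gamma^a$ in $B_f^\times$. Then $\Gamma/P\Gamma^1\cong N_\Gamma$, and $\Lambda_\Gamma:=\Lambda_\Gamma^1$ is an open compact subgroup of $B_f^1$ which contains $-1$ and is normalized by $\Gamma$. If the class of $a$ lies in $N_\Gamma$, then $\Lambda_\Gamma^a$ is a coset of $\Lambda_\Gamma$, and we let $m_\Gamma^a$ be the $\Lambda_\Gamma$-invariant measure on it of total mass $|N_\Gamma|^{-1}$. Otherwise $\Lambda_\Gamma^a$ is empty and we put $m_\Gamma^a=0$. The \emph{trace measures} of $\Gamma$ are the measures
\[
\mu_\Gamma^a=\Trd_*(m_\Gamma^a),\quad a\in k^\times,
\]
on $\A_f$. They are invariant under $t\mapsto-t$.

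Given finitely many lattices $\Gamma$ and elements $a$, including $a=1$, we call a finite set $S$ of finite places \emph{large} if it contains the places dividing $2$ or ramified in $B$, each $a$ is a unit outside $S$, and
\begin{align}\label{E:large}
\Lambda_\Gamma^a=\Lambda_{\Gamma,S}^a\times\prod_{v\notin S}\{g\in\GL_2(\mathcal O_v)\,\vert\,\det g=a\}.
\end{align}
Here $B_v$ is identified with ${\rm M}_2(k_v)$ by means of a fixed maximal order. Large sets exist, and any finite set containing a large set is large.

\subsection{Transplantation of cohomology}\label{SS:cohomology}

Let $K_\infty$ be a maximal compact subgroup of $G_\infty$. Put $\mathfrak H=G_\infty/K_\infty^\circ$, a disjoint union of $2^r$ copies of $\HH$, and $Y_\Gamma=\Gamma\backslash\mathfrak H$. Consider
\[
V=\varinjlim_\Gamma H^\bullet(Y_\Gamma,\Q),
\]
where $\Gamma$ runs through the congruence lattices in $G$. The groups $G$ and $K_\infty/K_\infty^\circ$ act on $V$, and the two actions commute and preserve degrees. The $L^2$-product of harmonic forms, divided by the volume, is a $G$-invariant inner product on $V_\R$.

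Let $\Gamma\subset G$ be an arithmetic lattice. Its orbits in $V$ are finite, so averaging defines a projection $e_\Gamma:V\to V^\Gamma$, which is orthogonal. The group $\Gamma^c=\Gamma\cdot P(B^1\cap\Lambda_\Gamma)$ is a congruence lattice. For every open subgroup $\Lambda'$ of $\Lambda_\Gamma$ we have $B^1\cap\Lambda_\Gamma=\Gamma^1\cdot(B^1\cap\Lambda')$. Hence
\begin{align}\label{E:closure}
V^\Gamma=V^{\Gamma^c}=H^\bullet(Y_{\Gamma^c},\Q).
\end{align}
For the same reason, if $\Gamma$ is a congruence lattice, then $\Gamma=\Gamma^c$ and $\Gamma^a=B^\times\cap\Lambda_\Gamma^a$.

For an open compact subgroup $K$ of $B_f^\times$, put ${\rm Sh}_K=B^\times\backslash(\mathfrak H\times B_f^\times/K)$, and let $\widehat V=\varinjlim_KH^\bullet({\rm Sh}_K,\Q)$. By Matsushima's formula \cite[VII]{BW2000} and the multiplicity one theorems for $B^\times$ (cf.\,\cite{JL1970}),
\begin{align}\label{E:Matsushima}
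\widehat V_\C=\bigoplus_{\pi\in\mathcal A}\pi_f\otimes H_\pi,\quad H_\pi=H^\bullet({\rm Lie}(G_\infty),K_\infty^\circ;\pi_\infty),
\end{align}
with pairwise non-isomorphic $\pi_f$. Here $\mathcal A$ is the set of automorphic representations $\pi$ of $(B\otimes_k\A)^\times$ such that $\pi_\infty$ factors through $G_\infty$ and $H_\pi\neq0$. Each $\pi_f$ is unitary and trivial on $k^\times$, so it is a representation of $G$.

Restriction to $\mathfrak H\times\{1\}$ defines a $G$-equivariant map ${\rm res}:\widehat V\to V$. We claim that it is surjective. The space $Y_{P(B^\times\cap K)}$ is a union of components of ${\rm Sh}_K$, so it suffices to see that every congruence lattice contains some $P(B^\times\cap K)$. Let $K(n)$ be the principal congruence subgroup of level $n$. By Chevalley's theorem \cite{Chevalley1951}, there is a multiple $n'$ of $n$ such that every unit of $k$ congruent to $1$ modulo $n'$ is the square of a unit congruent to $1$ modulo $n$. Then $P(B^\times\cap K(n'))\subset P(B^1\cap K(n))$, and the claim follows.

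We call $\pi\in\mathcal A$ \emph{unstable} if $\pi_f\cong\pi_f\otimes(\omega_f\circ\Nrd)$ for a non-trivial quadratic Hecke character $\omega$ which is trivial at the $r$ split real places. Otherwise $\pi$ is \emph{stable}. When $r=0$, unstable means dihedral. The group $\Aut(\C)$ permutes the $\pi_f$ and preserves this condition, so the stable and unstable parts of (\ref{E:Matsushima}) are defined over $\Q$. Let $V^\st$ and $V^\un$ be their images in $V$.

\begin{thm}\label{T:transplantation}
The following assertions hold.
\begin{itemize}
\item[(1)] $V$ is the orthogonal direct sum of $V^\st$ and $V^\un$. If $r\geq1$, then $V=V^\st$.
\item[(2)] Let $\Gamma_1,\Gamma_2\subset G$ be arithmetic lattices with $\mu_{\Gamma_1}^a=\mu_{\Gamma_2}^a$ for all $a\in k^\times$. Then there exists $x\in\Q[G]$ such that
\[
T=e_{\Gamma_2}\circ x:(V^\st)^{\Gamma_1}\longrightarrow(V^\st)^{\Gamma_2}
\]
is an isomorphism.
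\end{itemize}
\end{thm}

\subsection{Proof of Theorem \ref{T:transplantation}}

We need two lemmas on the restriction of $\pi_f$ to $G$.

\begin{lemma}\label{L:dimension}
Let $\pi\in\mathcal A$. Then $\pi_f$ is admissible as a representation of $B_f^1$. If $\Gamma_1$ and $\Gamma_2$ have the same trace measures, then $\dim\pi_f^{\Gamma_1}=\dim\pi_f^{\Gamma_2}$.
\end{lemma}

\begin{proof}
Suppose $B_v$ is split and $\pi_v$ is unramified. The group $\GL_2(\mathcal O_v)$ acts on $\pi_v^{\SL_2(\mathcal O_v)}$ through characters of the determinant. No ramified twist of $\pi_v$ is unramified, so this space is the spherical line. For a finite set $S$ of finite places, let $U\subset k_S^\times$ be an open compact subgroup on which the central character is trivial. If $\Lambda_S$ is open compact in $B_S^1$, then $\Lambda_SU$ is open in $B_S^\times$. These two facts give the admissibility.

Let $\Gamma$ be one of the two lattices, and let $a$ run through representatives of $N_{\Gamma_1}N_{\Gamma_2}$. Choose a large $S$ outside which $\pi$ is unramified. By smoothness $\pi_f^{\Gamma^1}=\pi_f^{\Lambda_\Gamma}$. Averaging over $\Gamma/P\Gamma^1$ and using (\ref{E:large}), we obtain
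\[
\dim\pi_f^\Gamma=\sum_a\tr\pi_f(m_\Gamma^a)=\sum_a\tr\pi_S(m_{\Gamma,S}^a),
\]
where the subscript $S$ denotes the projection of a measure to the places in $S$. Convolving $m_{\Gamma,S}^a$ with the Haar probability measure of $U$ does not change the operator, and gives a measure on $B_S^\times$ with locally constant density. The character $\Theta$ of $\pi_S$ is locally integrable \cite[\S\,7]{JL1970} and $U$-invariant. By Fubini's theorem,
\[
\tr\pi_S(m_{\Gamma,S}^a)=\int\Theta\,dm_{\Gamma,S}^a.
\]
The non-regular elements have measure zero. Regular elements of $B_S^\times$ with the same reduced trace and norm are conjugate, so on them $\Theta(g)=\theta(\Trd(g),\Nrd(g))$ for a function $\theta$. Therefore
\[
\dim\pi_f^\Gamma=\sum_a\int_{k_S}\theta(t,a)\,d\mu_{\Gamma,S}^a(t),
\]
which is the same for both lattices.
\end{proof}

\begin{lemma}\label{L:irreducible}
If $\pi\in\mathcal A$ is stable, then $\pi_f$ is an irreducible representation of $G$ and $\End_G(\pi_f)=\C$.
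\end{lemma}

\begin{proof}
Put $H=\A_f^\times B^\times B_f^1$. By smoothness and strong approximation, $G$ and $H$ have the same invariant subspaces and the same commutant $\mathcal E$ in $\pi_f$. Since $\pi_f$ is unitary and admissible for $B_f^1$, every invariant subspace has an invariant complement. So it suffices to show that $\mathcal E=\C$.

The double coset space $H\backslash B_f^\times/K$ is finite for every open $K$. Hence $\pi_f$ is generated under $H$ by the finite-dimensional space $\pi_f^\Lambda$, for some open compact $\Lambda\subset B_f^1$. Thus $\mathcal E$ embeds in $\End(\pi_f^\Lambda)$. The group $B_f^\times$ acts on $\mathcal E$ by conjugation through
\[
B_f^\times/H\cong\A_f^\times/\Nrd(B^\times)\A_f^{\times2},
\]
and an open subgroup fixing $\pi_f^\Lambda$ pointwise acts trivially. So $\mathcal E$ is a sum of eigenspaces for continuous characters $\chi$ of $\A_f^\times$ which satisfy $\chi^2=1$ and are trivial on $\Nrd(B^\times)$. The latter group consists of the elements of $k^\times$ that are positive at the ramified real places. Hence $\chi=\omega_f$ for a Hecke character $\omega$ trivial at the split real places. A non-zero eigenvector is an isomorphism $\pi_f\cong\pi_f\otimes(\chi\circ\Nrd)$. As $\pi$ is stable, only $\chi=1$ occurs, and Schur's lemma gives $\mathcal E=\C$.
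\end{proof}

We first prove assertion (1) of the theorem. Since ${\rm res}$ is surjective, $V=V^\st+V^\un$. Suppose the two summands are not orthogonal. Then there is a non-zero $G$-invariant sesquilinear pairing between $\pi_f$ and $\pi_f'$, with $\pi$ stable and $\pi'$ unstable. It is invariant under $B_f^1$. So for each finite $v$, the restrictions of $\pi_v$ and $\pi_v'$ to $B_v^1$ have a common constituent, and $\pi_v$ is a twist of $\pi_v'$ (cf.\,\cite[\S\,2]{GK1982}). But then $\pi_f$ has the same self-twists as $\pi_f'$, a contradiction.

Now let $r\geq1$ and suppose $\pi$ is unstable with character $\omega$. Then $\pi$ is infinite-dimensional. By strong multiplicity one and \cite{LL1979}, its Jacquet--Langlands transfer is induced from the quadratic extension attached to $\omega$. A real place $v$ where $B$ is split also splits in this extension, so $\pi_v$ is a principal series. On the other hand, $H_\pi\neq0$ forces $\pi_v$ to be the discrete series of weight $2$. Hence $V^\un=0$.

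We turn to (2). By Lemma \ref{L:irreducible}, $V_\C^\st$ is a direct sum of simple $\C[G]$-modules, each isomorphic to some $\pi_f$ and each with commutant $\C$. By (\ref{E:closure}), only finitely many of their isomorphism classes $M_1,\dots,M_n$ have non-zero invariants under $\Gamma_1$ or $\Gamma_2$. By Lemma \ref{L:dimension} we may choose linear isomorphisms $M_j^{\Gamma_1}\to M_j^{\Gamma_2}$. The Jacobson density theorem gives $x\in\C[G]$ inducing all of them. Then $e_{\Gamma_2}\circ x$ is an isomorphism over $\C$. Its determinant in rational bases is a polynomial in the finitely many coefficients of $x$. This polynomial is non-zero, so it does not vanish at some rational point. \qed

\section{Isospectral congruence manifolds}

\subsection{Spectral invariants}\label{SS:invariants}

Let $\Gamma_1$ and $\Gamma_2$ be torsion-free cocompact lattices in $G_\infty^\circ$, and put $X_j=\Gamma_j\backslash\HH$. We assume throughout that $\Gamma_1\subset G$ is a congruence lattice, and that one of the following holds:
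\begin{itemize}
\item[(A)] $(r,s)=(1,0)$, and $X_1$ and $X_2$ are isospectral.
\item[(B)] $\Gamma_2$ is a congruence lattice, and $X_1$ and $X_2$ are representation equivalent.
\item[(C)] $(r,s)=(0,1)$, $\Gamma_2$ is a congruence lattice, $X_1$ and $X_2$ are isospectral on functions, and $\overline k\neq k$ as subfields of $\C$.
\end{itemize}
In each case $\vol(X_1)=\vol(X_2)$ by Weyl's law.

For $g\in G_\infty$, put $u(g)=\tr(g)^2/\det(g)\in\R^r\times\C^s$. If no coordinate of $u(g)$ is $0$ or $4$, then $u(g)$ determines the conjugacy class of $g$, and the centralizer $C_g$ is a maximal torus. This applies to every non-trivial element of $\Gamma_j$. Choose Haar measures on the $C_g$ compatibly with conjugation, and define
\[
w_j(u)=\sum_{\substack{[\delta]\subset\Gamma_j\\ u(\delta)=u}}\vol\big((\Gamma_j\cap C_\delta)\backslash C_\delta\big),\quad u\neq4,
\]
where the sum is over conjugacy classes of $\Gamma_j$. In case (B) we have $w_1=w_2$. This follows from the Selberg trace formula, applied to a non-negative test function supported near one regular element.

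In rank one, let $\ell(\delta)$ be the translation length of $\delta$, and $\delta_0$ the primitive element of which $\delta$ is a positive power. Then $u(\delta)=\lambda+\lambda^{-1}+2$ with $|\lambda|=e^{\ell(\delta)}$, and the volume above is proportional to $\ell(\delta_0)$. In case (A), the lengths of the primitive closed geodesics of $X_1$ and $X_2$ agree, with multiplicities, by Huber's theorem \cite[Chapter 9]{Buser1992}. In case (C), the trace formula \cite[Chapter 5]{EGM1998} shows that for every $\ell>0$ the sum
\begin{align}\label{E:3-dim}
\sum_{[\delta]\subset\Gamma_j,\ \ell(\delta)=\ell}\frac{\ell(\delta_0)}{|u(\delta)-4|}
\end{align}
is independent of $j$.

We may assume that $\Gamma_2$ is an arithmetic lattice in the same group $G$. In case (C), $X_1$ and $X_2$ have the same set of lengths by (\ref{E:3-dim}). They are therefore commensurable by \cite[Theorem 1.1]{CHLR2008}, and we change the orientation of $X_2$ if necessary. In cases (A) and (B) we have $u(\Gamma_1)=u(\Gamma_2)$, and we recall the argument of \cite{Reid1992}. In case (A), $\Gamma_2$ is arithmetic because Takeuchi's criterion \cite{Takeuchi1975} depends only on the set of traces. For an arithmetic lattice $\Gamma$, the density of $\Gamma^1$ in the open group $\Lambda_\Gamma$ has two consequences. First, $u(\Gamma)$ spans $k\subset\R^r\times\C^s$ over $\Q$. Second, a finite place $v$ splits in $B$ if and only if $u(u-4)$ is a non-zero square in $k_v$ for some $u\in u(\Gamma)$. Thus $u(\Gamma)$ determines $k$ and $B$, and by the Skolem--Noether theorem a conjugate of $\Gamma_2$ lies in $G$. Since $G$ meets every component of $G_\infty$, we can conjugate within $G_\infty^\circ$.

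\subsection{Comparison of trace measures}

\begin{prop}\label{P:measures}
In each of the cases (A), (B), and (C), we have $\mu_{\Gamma_1}^a=\mu_{\Gamma_2}^a$ for all $a\in k^\times$.
\end{prop}

We replace the subscript $\Gamma_j$ by $j$. Fix $a$ with class in $N=N_1N_2$; for other $a$ both measures vanish. For $\delta\in\Gamma_j$, the class of $u(\delta)$ in $k^\times/k^{\times2}$ is $\Nrd(\delta)$.

\subsubsection{The case of surfaces}

Assume (A). Let $\phi$ be an even, locally constant, compactly supported function on $\A_f$. For $\delta\in\Gamma_j$, put $F(\delta)=\phi(\Trd(\gamma))$ if $\delta$ has a lift $\gamma\in\Gamma_j^a$, and $F(\delta)=0$ otherwise. The lift is unique up to sign, so $F$ is a well-defined class function. On the compact set $\Lambda_j^a$, the function $\phi\circ\Trd$ is right invariant under an open subgroup of $\Lambda_j$. Hence $F$ factors through a finite quotient of $\Gamma_j$. As $\Gamma_j^a$ is dense in $\Lambda_j^a$, the mean of $F$ on this quotient is $\int\phi\,d\mu_j^a$.

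The Chebotarev theorem for closed geodesics (\cite{Sarnak1980}, \cite{PP1986}) states that the primitive conjugacy classes, ordered by length, are equidistributed in every finite quotient of $\Gamma_j$. So $\int\phi\,d\mu_j^a$ is the limit, as $\ell\to\infty$, of the average of $F$ over the primitive classes of length at most $\ell$. On the other hand,
\[
F(\delta)=\begin{cases}\phi\big(\sqrt{a\,u(\delta)}\big)&\mbox{ if $a\,u(\delta)\in k^{\times2}$},\\0&\mbox{ otherwise},\end{cases}
\]
and $u(\delta)=4\cosh^2(\ell(\delta)/2)\in k\subset\R$. Thus $F(\delta)$ is a function of $\ell(\delta)$ which does not depend on $j$, and the two limits agree. Both measures are even, so they are equal. \qed

\subsubsection{Counting conjugacy classes}

Assume (B) or (C), and let $S$ be large. Call $t\in k_S$ regular if $t^2-4a$ is invertible. The other $t$ form a null set for $\mu_{j,S}^a$. Over the regular set, the map $\Trd$ on $\{g\in B_S^\times\,\vert\,\Nrd(g)=a\}$ is a submersion, and each fibre $\Omega_S(t)$ is empty or a single $B_S^\times$-conjugacy class. So on the regular set $\mu_{j,S}^a$ has the continuous density
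\begin{align}\label{E:density}
\rho_j(t)=\frac{\vol(\Omega_S(t)\cap\Lambda_{j,S}^a)}{|N_j|\cdot\vol(\Lambda_{j,S})},
\end{align}
where $\Omega_S(t)$ carries a conjugation-invariant measure independent of $j$.

\begin{lemma}\label{L:counting}
Let $\gamma\in\Gamma_1^a\cup\Gamma_2^a$ and $t=\Trd(\gamma)$. Assume ${\rm ord}_v(t^2-4a)=1$ for some finite $v\notin S$. Then there is a constant $c>0$ such that $w_j(t^2/a)=c\cdot\rho_j(t)$ for $j=1,2$.
\end{lemma}

\begin{proof}
We write $\doteq$ for equality up to a positive factor independent of $j$. If $a\notin N_j$, both sides vanish, so assume $a\in N_j$. The hypothesis implies that $t\neq0$ and that the quadratic extension $L=k(\gamma)$ is ramified at $v$. Let $\omega$ be its quadratic character. Let $\Omega$ and $\Omega_f$ be the conjugacy classes of $\gamma$ under $B^\times$ and $B_f^\times$, and fix a $B_f^\times$-invariant measure on $\Omega_f$.

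An element $\delta\in G$ with $u(\delta)=t^2/a$ has a unique lift to $\Omega$. Since $\Gamma_j$ is a congruence lattice, $\delta\in\Gamma_j$ if and only if this lift lies in $\Lambda_j^a$. In the definition of $w_j$, we may use classes and centralizers under $P\Gamma_j^1$ instead of $\Gamma_j$; this multiplies the sum by the index $|N_j|$.

Consider the contribution of the $B^1$-orbit of an element $\eta\in\Omega$. Let $D$ be the norm one torus of $k(\eta)\cong L$, with Haar measures transported from $L$, and put $D_\infty=D(k\otimes_\Q\R)$. The map $D_\infty\to C_\eta$ has compact kernel and finite cokernel, and the kernel meets $D(k)$ in $\{\pm1\}$. By strong approximation $B^1/\Gamma_j^1=B_f^1/\Lambda_j$. Up to a constant, the contribution is therefore
\begin{align*}
&\sum_{x\in D(k)\backslash B_f^1/\Lambda_j}{\bf 1}_{\Lambda_j^a}(x^{-1}\eta x)\vol\big((D(k)\cap x\Lambda_jx^{-1})\backslash D_\infty\big)\\
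&\quad=\frac{\vol(D(k)\backslash D(\A))}{\vol(\Lambda_j)}\int_{D(\A_f)\backslash B_f^1}{\bf 1}_{\Lambda_j^a}(x^{-1}\eta x)\,dx
\ \doteq\ \frac{\vol(\Omega_f(\eta)\cap\Lambda_j^a)}{\vol(\Lambda_j)},
\end{align*}
where $\Omega_f(\eta)$ is the $B_f^1$-orbit of $\eta$, which is open in $\Omega_f$. The constants do not depend on $\eta$, because conjugation by $B^\times$ preserves all the measures.

The reduced norm of a conjugating element indexes the $B^1$-orbits in $\Omega$ and the $B_f^1$-orbits in $\Omega_f$. The map from the former to the latter becomes the homomorphism
\[
\Nrd(B^\times)/{\rm N}_{L/k}(L^\times)\longrightarrow\A_f^\times/{\rm N}_{L/k}(\A_{L,f}^\times).
\]
Its kernel is finite by the Hasse norm theorem. Its image contains the kernel of $\omega_f$. Indeed, if $\omega_f(y)=1$, then the idele $(1_\infty,y)$ is a norm times some $z\in k^\times$. This $z$ is positive at the real places which become complex in $L$, and these include the real places ramified in $B$. So the orbits $\Omega_f(\eta)$ cover, each equally often, either all of $\Omega_f$ or the half of it defined by $\omega_f=1$.

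Since $L$ is ramified at $v$, there is $g\in\GL_2(\mathcal O_v)$ with $\omega_v(\det g)=-1$. Conjugation by $g$ exchanges the two halves of $\Omega_f$, and preserves $\Lambda_j^a$ by (\ref{E:large}). In both cases we get
\[
w_j(t^2/a)\doteq\frac{\vol(\Omega_f\cap\Lambda_j^a)}{|N_j|\cdot\vol(\Lambda_j)}.
\]
By (\ref{E:large}), the factor of the right-hand side away from $S$ is independent of $j$. It is non-zero because $\gamma$ is integral outside $S$. The factor at $S$ is (\ref{E:density}) up to a constant.
\end{proof}

\subsubsection{The representation equivalent case}

Assume (B). Choose a finite place $v\notin S$ at which $a$ is a square. The condition ${\rm ord}_v(t^2-4a)=1$ defines a non-empty open subset of the factor at $v$ in (\ref{E:large}), as one sees by taking $t=2\sqrt a+\varpi_v$. Hence the traces of the $\gamma\in\Gamma_1^a\cup\Gamma_2^a$ satisfying it are dense in $\Trd(\Lambda_{1,S}^a\cup\Lambda_{2,S}^a)$. At these traces $\rho_1=\rho_2$, by Lemma \ref{L:counting} and the equality $w_1=w_2$. By continuity, $\mu_{1,S}^a=\mu_{2,S}^a$. This holds for every large $S$, so $\mu_1^a=\mu_2^a$. \qed

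\subsubsection{The case of $3$-manifolds}

Assume (C). Put $k'=k\overline k\subset\C$. Let $p$ be a large prime, below no place of $S$, which splits completely in the field generated over $k'$ by $\sqrt{-1}$ and the square roots of representatives of $N$. Fix an embedding $\iota:k'\to\Q_p$. The distinct embeddings $z\mapsto\iota(z)$ and $z\mapsto\iota(\overline z)$ of $k$ define distinct places $v$ and $v'$. We impose the following non-empty open conditions on $t=\Trd(\gamma)$:
\begin{align}\label{E:generic}
{\rm ord}_v(t^2-4a)=1,\qquad t^2-4a\in\mathcal O_{v'}^{\times2}.
\end{align}
By the argument in case (B), it suffices to prove $w_1(u)=w_2(u)$ for $u=t^2/a$ whenever $\gamma\in\Gamma_1^a\cup\Gamma_2^a$ satisfies (\ref{E:generic}). In view of (\ref{E:3-dim}), this follows once we show that every $\delta\in\Gamma_1\cup\Gamma_2$ with $\ell(\delta)=\ell(\gamma)$ has $u(\delta)=u$.

Write $u=\lambda+\lambda^{-1}+2$ and $u(\delta)=\nu+\nu^{-1}+2$ with $|\lambda|=|\nu|>1$, and put $d=u(u-4)$. Then $k'(\lambda)=k'(\sqrt d)$, and $d$ has the same square class in $k$ as $t^2-4a$. By (\ref{E:generic}), neither $d$ nor $d\overline d$ is a square in $k'$. As $k'$ is stable under complex conjugation, $\overline d$ is not a square either. So there is an automorphism over $k'$ which fixes $\lambda$ and inverts $\overline\lambda$.

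Apply this automorphism to $\lambda\overline\lambda=\nu\overline\nu$. Comparing absolute values, we find $\lambda/\overline\lambda=(\nu/\overline\nu)^{\pm1}$. Hence $\nu\in\{\pm\lambda,\pm\overline\lambda\}$, and
\[
u(\delta)\in\{u,\ 4-u,\ \overline u,\ 4-\overline u\}.
\]
The element $4-u=-(t^2-4a)/a$ is not a square at $v$, so its class is not in $N$ and it cannot equal $u(\delta)$. The last two possibilities give $u\in k\cap\overline k$. This is a proper subfield of $k$, hence totally real, because $k$ has only one complex place. Then $d\overline d=d^2$ would be a square. Therefore $u(\delta)=u$. \qed

\subsection{Jacobians}

In this section $(r,s)=(1,0)$. We identify $\mathfrak H$ with $\C\smallsetminus\R$, on which $G$ acts holomorphically. If $X=\Gamma\backslash\HH^2$, then $Y_\Gamma=X\sqcup\overline X$, where $\overline X$ is the complex conjugate surface.

\begin{lemma}\label{L:conjugate}
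If $X$ is a congruence surface, then $\Jac(X)$ and $\Jac(\overline X)$ are isogenous.
\end{lemma}

\begin{proof}
For a rational Hodge structure $M$ of weight one, let $\overline M$ be obtained by exchanging $M^{1,0}$ and $M^{0,1}$. The surface $X$ is covered by a component of some ${\rm Sh}_K$. It therefore suffices to show that $M\cong\overline M$ for every simple constituent $M$ of the polarizable Hodge structure $W=H^1({\rm Sh}_K,\Q)$.

Let $\mathcal H\subset\End(W)$ be the image of the rational Hecke algebra of level $K$. It acts by morphisms of Hodge structures, and it is semisimple by (\ref{E:Matsushima}). Complex conjugation on $\mathfrak H$ induces an involution $F_\infty$ of $W$ which commutes with $\mathcal H$ and exchanges $W^{1,0}$ and $W^{0,1}$. Each $H_\pi$ contributing to $W$ is the sum of one line of each Hodge type. So the $F_\infty$-invariants of $W$ form a faithful $\mathcal H$-module whose complexification is multiplicity-free. It follows that each simple factor of $\mathcal H$ is a matrix algebra over a number field.

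Thus $W$ is a direct sum of Hodge structures $\varepsilon W$, with $\varepsilon$ a primitive idempotent of $\mathcal H$. Each $\varepsilon W$ is stable under $F_\infty$ and has dimension $2$ over the field $E=\varepsilon\mathcal H\varepsilon$. Let $M$ be a simple constituent of $\varepsilon W$. If $\varepsilon W$ is isotypic, then the isomorphism $F_\infty:\varepsilon W\to\overline{\varepsilon W}$ gives $M\cong\overline M$. Otherwise its isotypic components have dimension $1$ over $E$. Then $M$ is the Hodge structure attached to a CM-field and a CM-type (cf.\,\cite[\S\,5]{Shimura1998}), and the complex conjugation of that field gives $M\cong\overline M$.
\end{proof}

\begin{thm}\label{T:Jacobian}
Assume (A). Then $\Gamma_2$ is a congruence lattice, and $\Jac(X_1)$ and $\Jac(X_2)$ are isogenous.
\end{thm}

\begin{proof}
By Proposition \ref{P:measures}, Theorem \ref{T:transplantation}, and (\ref{E:closure}), we have an isomorphism
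\[
T:H^1(Y_{\Gamma_1},\Q)\longrightarrow H^1(Y_{\Gamma_2^c},\Q).
\]
So the Riemann surface $\Gamma_2^c\backslash\HH^2$ has the same genus as $X_1$. This is also the genus of $X_2$, since the areas agree, and it is at least $2$. By the Riemann--Hurwitz formula, the map $X_2\to\Gamma_2^c\backslash\HH^2$ has degree one. Hence $\Gamma_2=\Gamma_2^c$.

The map $T$ is given by a rational combination of elements of $G$, so it respects Hodge structures. By Lemma \ref{L:conjugate}, we get $H^1(X_1,\Q)^{\oplus2}\cong H^1(X_2,\Q)^{\oplus2}$. Polarizable Hodge structures are semisimple, so $H^1(X_1,\Q)\cong H^1(X_2,\Q)$. Equivalently, the Jacobians are isogenous.
\end{proof}

\subsection{Regulators}\label{SS:regulator}

We return to general $(r,s)$. For a congruence quotient $X=\Gamma\backslash\HH$, the space $H^\bullet(X,\Q)$ consists of the invariants of $K_\infty/K_\infty^\circ$ in $V^\Gamma$. Put $H^i(X)^\st=H^i(X,\Q)\cap V^\st$. Let $R_i^\st(X)$ be the covolume, for the $L^2$-norm, of the lattice of integral classes in $H^i(X)^\st\otimes\R$. If $r\geq1$, then $R_i^\st(X)=R_i(X)$ by Theorem \ref{T:transplantation}-(1).

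\begin{thm}\label{T:regulator}
Assume (B) or (C). For all $i$, we have $\dim H^i(X_1)^\st=\dim H^i(X_2)^\st$ and
\[
\frac{R_i^\st(X_1)^2}{R_i^\st(X_2)^2}\in\Q^\times.
\]
\end{thm}

\begin{proof}
By Proposition \ref{P:measures}, Theorem \ref{T:transplantation} applies. The map $T=e_{\Gamma_2}\circ x$ preserves degrees and commutes with $K_\infty/K_\infty^\circ$, so it restricts to an isomorphism $H^i(X_1)^\st\to H^i(X_2)^\st$. Write $x=\sum_gc_gg$ with $c_g\in\Q$. The adjoint of $T$ for the invariant inner product is $T^*=e_{\Gamma_1}\circ\sum_gc_gg^{-1}$, which is also defined over $\Q$. Since $\vol(X_1)=\vol(X_2)$, it is the adjoint for the $L^2$-products as well.

Choose bases of the two lattices, with Gram matrices $A_1$ and $A_2$. In these bases ${}^tT\cdot A_2=A_1\cdot T^*$. Taking determinants,
\[
\frac{R_i^\st(X_1)^2}{R_i^\st(X_2)^2}=\frac{\det A_1}{\det A_2}=\frac{\det T}{\det T^*}\in\Q^\times.\qedhere
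\]
\end{proof}

\section{A counterexample of genus $9$}\label{S:example}

\subsection{Basic setting}

Let $\mathfrak p$ and $\mathfrak q$ be primes of $\Z[\sqrt{-1}]$ above $13$ and $17$. The primes $\mathfrak p,\overline{\mathfrak p},\mathfrak q,\overline{\mathfrak q}$ are distinct. By the Chinese remainder theorem, there exist $\alpha,\beta,\delta\in\Z[\sqrt{-1}]$ with
\begin{align}\label{E:congruences}
(\alpha,\overline\alpha,\beta,\overline\beta,\delta,\overline\delta)\equiv
\begin{cases}(1,2,3,4,1,5)&({\rm mod}\ \mathfrak p),\\(1,2,1,3,4,5)&({\rm mod}\ \mathfrak q).\end{cases}
\end{align}
These congruences show that the set
\[
\Sigma=\{\pm\alpha,\pm\overline\alpha,\pm\beta,\pm\overline\beta,\pm\delta,\pm\overline\delta\}\subset\C
\]
has twelve elements. We use two partitions of $\Sigma$:
\begin{align*}
P_1&=\{\alpha,\overline\alpha,\beta,-\beta\},&P_2&=\{-\alpha,-\overline\alpha,\delta,-\overline\delta\},&P_3&=\{\overline\beta,-\overline\beta,-\delta,\overline\delta\},\\
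Q_1&=\{\alpha,\overline\alpha,\beta,-\beta\},&Q_2&=\{-\alpha,-\overline\alpha,-\delta,\overline\delta\},&Q_3&=\{\overline\beta,-\overline\beta,\delta,-\overline\delta\}.
\end{align*}
They are related by
\begin{align}\label{E:blocks}
Q_1=P_1,\quad Q_2=\overline{P_2},\quad Q_3=-P_3.
\end{align}
For $A\subset\Sigma$, put $f_A(z)=\prod_{\xi\in\Sigma\smallsetminus A}(z-\xi)$. When $|A|=4$, let $C_A$ be the curve $y^2=f_A(z)$, which has genus $3$.

\subsection{The counterexample}

Let $X_P$ be the smooth projective curve with function field $\C(z,\sqrt{f_{P_1}},\sqrt{f_{P_2}})$. It is defined over $\Q(\sqrt{-1})$. It is a $(\Z/2)^2$-cover of $\mathbb P^1$, ramified with index $2$ over each point of $\Sigma$ and nowhere else, so its genus is $9$. The intermediate double covers are $C_{P_1}$, $C_{P_2}$, and $C_{P_3}$. Hence $\Jac(X_P)$ is isogenous to
\[
J_P=\Jac(C_{P_1})\times\Jac(C_{P_2})\times\Jac(C_{P_3}),
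\]
an abelian variety over $\Q(\sqrt{-1})$. Define $X_Q$ and $J_Q$ in the same way.

\begin{thm}\label{T:example}
The surfaces $X_P$ and $X_Q$ are isospectral. There is no $\sigma\in\Aut(\C)$ such that $\Jac(X_Q)$ is isogenous to ${}^\sigma\!\Jac(X_P)$.
\end{thm}

\begin{proof}
The first assertion is Proposition \ref{P:archimedean} below. For an abelian variety $J$ with semistable reduction at a prime $\mathfrak l$, let $\tau_{\mathfrak l}(J)$ be the toric rank of the reduction. It is unchanged by finite extensions of the base field and by isogenies (cf.\,\cite[\S\S\,7.3, 7.4]{BLR1990}). An isogeny over $\C$ between abelian varieties over a number field is defined over a finite extension, so it preserves toric ranks.

The conjugate ${}^\sigma\!J_P$ is either $J_P$ or its complex conjugate $\overline{J_P}$. By Proposition \ref{P:non-archimedean} below,
\[
\tau_{\mathfrak p}(J_P)=2\neq3=\tau_{\mathfrak p}(J_Q),\qquad
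\tau_{\mathfrak q}(\overline{J_P})=\tau_{\overline{\mathfrak q}}(J_P)=2\neq3=\tau_{\mathfrak q}(J_Q).
\]
So neither is isogenous to $J_Q$.
\end{proof}

\subsection{Non-archimedean computations}

\begin{prop}\label{P:non-archimedean}
The abelian varieties $J_P$ and $J_Q$ have semistable reduction at $\mathfrak p$, $\mathfrak q$, and $\overline{\mathfrak q}$. We have
\[
\tau_{\mathfrak p}(J_P)=\tau_{\overline{\mathfrak q}}(J_P)=2,\qquad\tau_{\mathfrak p}(J_Q)=\tau_{\mathfrak q}(J_Q)=3.
\]
\end{prop}

\begin{proof}
By (\ref{E:congruences}), modulo each of the three primes exactly two disjoint pairs of points of $\Sigma$ become congruent. The reduction of $C_A$ is therefore a geometrically irreducible nodal curve, with one node for each congruent pair disjoint from $A$. Its Jacobian is semi-abelian, with toric rank equal to the number of nodes \cite[\S\,9.2]{BLR1990}. Thus a congruent pair contributes $2$ to the toric rank of $J_P$ if it lies in one block of $P$, and $1$ if it meets two blocks. The same holds for $Q$. The contributions are as follows:
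\[
\begin{array}{c|c|c|c}
\mbox{prime}&\mbox{congruent pairs}&J_P&J_Q\\\hline
\mathfrak p&\{\alpha,\delta\},\ \{-\alpha,-\delta\}&1+1&1+2\\
\mathfrak q&\{\alpha,\beta\},\ \{-\alpha,-\beta\}&2+1&2+1\\
\overline{\mathfrak q}&\{\overline\alpha,\overline\beta\},\ \{-\overline\alpha,-\overline\beta\}&1+1&1+1
\end{array}
\]
The stated values are read off from the table.
\end{proof}

\subsection{Archimedean computations}

\begin{prop}\label{P:archimedean}
The hyperbolic surfaces $X_P$ and $X_Q$ are isospectral.
\end{prop}

\begin{proof}
Let $O$ be the orbifold $\mathbb P^1(\C)$ with cone points of order $2$ at $\Sigma$. Its Euler characteristic is $-4$, so it has a unique conformal hyperbolic metric. By uniqueness, $z\mapsto\overline z$ and $z\mapsto-z$ are isometries of $O$. The map $X_P\to O$ is an orbifold covering, and the pullback metric is the hyperbolic metric of $X_P$.

For $|A|=4$, let $O_A$ be the orbifold double cover of $O$ with underlying curve $C_A$. Let $L^2(O_A)^-$ be the space of functions which are odd under its deck involution. Decomposing under the deck group $(\Z/2)^2$, we have an isomorphism
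\[
L^2(X_P)\cong L^2(O)\oplus\bigoplus_{j=1}^3L^2(O_{P_j})^-
\]
compatible with the Laplacians, and likewise for $X_Q$. The maps $(z,y)\mapsto(\overline z,\overline y)$ and $(z,y)\mapsto(-z,y)$ are isometries $O_A\to O_{\overline A}$ and $O_A\to O_{-A}$ commuting with the deck involutions. By (\ref{E:blocks}), the Laplacians on $L^2(O_{P_j})^-$ and $L^2(O_{Q_j})^-$ have the same spectrum for each $j$.
\end{proof}

\end{document}
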